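\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\e}{\epsilon}
\newcommand{\na}{\nabla}
\newcommand{\cH}{\mathcal H}
\newcommand{\Hp}{\mathcal H^{n+1}_p}
\newcommand{\dv}{\operatorname{div}}

\title[Blow-ups on the zero set of a subcaloric function]{Rectifiability and uniqueness of blow-ups on the zero set of a nonnegative subcaloric function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a nonnegative subsolution of the heat equation has a unique blowup at almost every point of its zero set, with respect to parabolic Hausdorff measure of codimension one. Almost all points where this blowup is nonzero lie on countably many regular $\mathrm{Lip}(1,1/2)$ graphs. The theorems of Allen, Kriventsov, and Neumayer on points with positive Alt-Caffarelli-Friedman (ACF) limit follow by applying this to two time-independent functions. For two subsolutions with disjoint supports, we also prove that the ACF limit determines the geometric mean of their Riesz measures. As an application, we solve the one-phase and two-phase rectifiability problems for caloric measure in arbitrary open sets.
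\end{abstract}

\maketitle

\section{Introduction}

The rate at which a solution of a partial differential equation vanishes on a set carries information about the geometry of that set. For the Laplacian, two basic instances of this principle answer questions of Bishop \cite{Bis}: harmonic measure is rectifiable where it is absolutely continuous with respect to surface measure \cite{AHM}, and also where it is mutually absolutely continuous with the harmonic measure of a disjoint domain \cite{AMT,AMTV}. Both proofs depend on the theory of the Riesz transform \cite{NTV}.

A third instance is due to Allen, Kriventsov, and Neumayer \cite{AKN}. For continuous nonnegative subharmonic functions $u,v$ on a ball in $\R^n$ with $uv=0$, consider the monotone quantity of Alt, Caffarelli, and Friedman \cite{ACF},
\begin{equation}\label{e:ACF}
J^{\rm ell}_x(r)=\frac1{r^4}\int_{B_r(x)}\frac{|\na u|^2}{|x-y|^{n-2}}\,dy\int_{B_r(x)}\frac{|\na v|^2}{|x-y|^{n-2}}\,dy .
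\end{equation}
They proved that $\{x:J_x^{\rm ell}(0^+)>0\}$ is $\cH^{n-1}$-rectifiable, and that $u$ and $v$ have unique blowups at $\cH^{n-1}$-a.e.\ point of this set. Their argument combines a sharp stability inequality for \eqref{e:ACF} from \cite{AKN1} with the methods of Naber and Valtorta \cite{NV}. Fleschler, Tolsa, and Villa \cite{FTV} later obtained rectifiability from a weaker, purely geometric square function condition on two disjoint subsets of $\R^n$.

In this paper we strengthen the theorems of \cite{AKN} in three ways. We show that one function suffices, so that no monotonicity formula enters the hypothesis. We replace the Laplacian by the heat operator. Finally, when there are two functions, we determine exactly where the ACF limit is positive and what its value is, up to null sets. These results yield the caloric versions of both theorems on harmonic measure above; see Section~\ref{ss:caloric}.

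To state them, fix $n\ge1$ and write $X=(x,t)\in\R^n\times\R$. Set
\[
\|X\|=\max\{|x|,|t|^{1/2}\},\qquad Q_r(X)=\{Y:\|Y-X\|<r\},\qquad r\circ X=(rx,r^2t).
\]
Let $\Hp$ be the $(n+1)$-dimensional Hausdorff measure of the metric $\|X-Y\|$, normalized to agree with Lebesgue measure on $\{x_n=0\}$. A \emph{regular graph} is a set which, after a rotation in $x$, has the form $\{x_n=\psi(x',t)\}$, where $\psi:\R^{n-1}\times\R\to\R$ is Lipschitz for the parabolic metric and $D_t^{1/2}\psi$ has bounded mean oscillation over parabolic balls. Here $D_t^{1/2}$ is the Fourier multiplier $|\tau|^{1/2}$ in time. We call a set \emph{parabolically rectifiable} if, for each $L>0$, it is covered up to an $\Hp$-null set by countably many regular graphs with Lipschitz constant at most $L$. This implies rectifiability both in the sense of Mattila \cite{Mat} and in the sense proposed in \cite{BEFS}.

Let $H=\Delta-\partial_t$, let $U\subset\R^{n+1}$ be open, and suppose that $u\in L^\infty_{loc}(U)$ satisfies
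\begin{equation}\label{e:setup}
u\ge0,\qquad \mu_u:=Hu\ge0\quad\text{in the sense of distributions in }U.
\end{equation}
Continuity is not assumed, and we use the standard upper semicontinuous representative of $u$ (see Section~\ref{ss:basic}). Our object of study is the part of the zero set where $u$ does not vanish faster than linearly:
\[
\Sigma(u)=\Big\{X\in U:\ u(X)=0,\quad \limsup_{r\to0}\frac1r\sup_{Q_r(X)}u>0\Big\}.
\]

\begin{theorem}[Rectifiability]\label{t:rect}
If $u$ satisfies \eqref{e:setup}, then $\Sigma(u)$ is parabolically rectifiable.
\end{theorem}

The definition of $\Sigma(u)$ asks for linear growth only along one sequence of scales. Almost everywhere, this forces a first order expansion at all scales.

\begin{theorem}[Uniqueness of blowups]\label{t:unique}
Let $u$ satisfy \eqref{e:setup}. For $\Hp$-a.e.\ $X\in\{u=0\}$ there are $a,b\ge0$ and $e\in\mathbb S^{n-1}$ such that, as $r\to0$,
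\begin{equation}\label{e:blowup}
u^{X,r}(Y):=\frac{u(X+r\circ Y)}{r}\ \longrightarrow\ a(y\cdot e)^++b(y\cdot e)^-,\qquad Y=(y,s).
\end{equation}
The functions and their spatial gradients converge strongly in $L^2_{loc}(\R^{n+1})$, and $a+b>0$ if and only if $X\in\Sigma(u)$.
\end{theorem}

Now suppose that $u$ and $v$ both satisfy \eqref{e:setup} and $uv=0$ a.e. Let $G$ be the heat kernel, extended by zero to $t\le0$. Caffarelli's parabolic version \cite{Caf} of \eqref{e:ACF} is
\[
J_X(r)=I_X(r;u)\,I_X(r;v),\qquad I_X(r;u)=\frac1{r^2}\int_{t-r^2}^t\int_{\R^n}|\na(\chi u)|^2\,G(x-y,t-s)\,dy\,ds,
\]
where $\chi(y)$ is a cutoff function equal to $1$ near $x$. Put $J_X(0^+)=\limsup_{r\to0}J_X(r)$, which does not depend on $\chi$, and let $\Gamma^*=\{X:J_X(0^+)>0\}$. For measures $\mu=f\lambda$ and $\nu=g\lambda$, we write $\sqrt{\mu\nu}=\sqrt{fg}\,\lambda$. This measure is independent of $\lambda$, and it vanishes exactly when $\mu\perp\nu$.

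\begin{theorem}[The ACF limit]\label{t:two}
Let $u,v$ satisfy \eqref{e:setup} with $uv=0$ a.e. Then $\Gamma^*$ coincides with $\Sigma(u)\cap\Sigma(v)$ up to an $\Hp$-null set, so it is parabolically rectifiable. At $\Hp$-a.e.\ $X\in\Gamma^*$ the blowups of $u$ and $v$ are $a(y\cdot e)^+$ and $b(y\cdot e)^-$ with $a,b>0$, and $J_X(r)\to a^2b^2/4$. Moreover,
\begin{equation}\label{e:identity}
\sqrt{\mu_u\mu_v}=\big(4J_X(0^+)\big)^{1/4}\ \Hp|_{\Gamma^*}.
\end{equation}
In particular, $\mu_u$ and $\mu_v$ are mutually singular on $U\setminus\Gamma^*$.
\end{theorem}

\subsection{Discussion of the proofs}
We use neither singular integrals nor a Reifenberg theorem. Given a compact set $E$ on which $u$ vanishes at least linearly, we smooth out the part of $\mu_u$ that lies off $E$, as in a Calder\'on-Zygmund decomposition. This produces a Lipschitz function $w\ge u$ which vanishes on $E$. The essential point is that $w$ is still nonnegative, so we can integrate by parts over its superlevel sets without knowing anything about the shape of $E$. We find that $w(|D^2w|^2+w_t^2)$ is integrable. For Green functions of domains with Ahlfors regular boundary, square function estimates of this type appear in work of Lewis and Vogel \cite{LV} and in \cite{HLMN}. For the heat equation they were used by Bortz, Hofmann, Martell, and Nystr\"om \cite{BHMN1,BHMN2}. Our identity \eqref{e:div} with $F(p)=|p|^2$ is a pointwise form of that integration by parts.

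The square function estimate shows that blowups are piecewise affine at almost every point, but it allows their slopes and directions to drift with the scale. To exclude this, we attach to each homogeneous polynomial $F$ of degree at least two a space-time vector field whose divergence is a measure. The densities of these measures with respect to $\mu_u$ record the moments of the gradient of any blowup, and hence determine it. Thus we reverse the order of \cite{AKN}: uniqueness of blowups comes first, and rectifiability is deduced from it.

Monotonicity is needed only for \eqref{e:identity}. As in \cite{KPT,AMT}, it bounds density ratios at small scales by those at large scales, and the difficulty is to show that the density does not tend to zero. For harmonic measure this step uses Riesz transforms \cite{AMT,AMTV,LT}. Here it follows from the sign of the quadratic terms in \eqref{e:div}.

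\subsection{Quantitative estimates}
By \eqref{e:identity}, the Cauchy-Schwarz inequality, and \eqref{e:basic} below, if $Q_2\subset U$ then
\[
\Hp\big(\{X\in Q_1:J_X(0^+)\ge\e\}\big)\le C(n)\,\e^{-1/4}\,\|u\|_{L^1(Q_2)}^{1/2}\|v\|_{L^1(Q_2)}^{1/2}.
\]
For time-independent functions, \cite{AKN} also contains a covering estimate at positive scales, whose constant depends on $\e$ through a compactness argument. The next theorem collects our results in that setting and makes this constant explicit.

\begin{theorem}\label{t:ell}
Let $n\ge2$, and let $u,v\ge0$ be subharmonic in $B_{10}\subset\R^n$ with $uv=0$ a.e. Then $\Gamma^*_{\rm ell}=\{x:J_x^{\rm ell}(0^+)>0\}$ is $\cH^{n-1}$-rectifiable. At $\cH^{n-1}$-a.e.\ point of $\Gamma^*_{\rm ell}$, the rescalings of $u,v$ converge in $W^{1,2}_{loc}$ to $a(y\cdot e)^+$, $b(y\cdot e)^-$ with $a,b>0$, and
\[
\sqrt{\Delta u\,\Delta v}=2\,|\mathbb S^{n-1}|^{-1/2}\,J_x^{\rm ell}(0^+)^{1/4}\ \cH^{n-1}|_{\Gamma^*_{\rm ell}}.
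\]
For $\e>0$ and $0<r\le1/8$, the set $\{x\in B_1:J_x^{\rm ell}(r)\ge\e\}$ can be covered by $N$ balls of radius $r$, where
\begin{equation}\label{e:cover}
N\le C(n)\big(J_0^{\rm ell}(4)/\e\big)^{1/4}\,r^{1-n}.
\end{equation}
\end{theorem}

\section{Examples and Applications}

We first illustrate the sharpness of the main theorems and then apply them to caloric measure.

\subsection{Examples}

\begin{example}[Wedges]
For $u=ax_n^++bx_n^-$ with $a,b>0$ we have $\Sigma(u)=\{x_n=0\}$, so both terms in \eqref{e:blowup} are needed. Any $v$ with $uv=0$ vanishes a.e., so the ACF formula gives no information about this set.
\end{example}

\begin{example}[Spirals]
Allen and Kriventsov \cite{AK} constructed a time-independent pair with positive ACF limit at the origin whose blowups there are not unique. The exceptional set in Theorem~\ref{t:unique} can therefore be nonempty.
\end{example}

\begin{example}[Regular graphs]
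Consider the two domains bounded by a regular graph, with poles at time $T$. By Lewis and Murray \cite{LM}, both caloric measures have the same null sets as $\Hp$ on the part of the graph where $t<T$. Apply \eqref{e:identity} to the Green functions \eqref{e:green}, with time reversed. It shows that almost all of this part of the graph belongs to $\Gamma^*$. Thus arbitrary regular graphs occur in Theorems~\ref{t:rect} and~\ref{t:two}.
\end{example}

\subsection{Bishop's problems for caloric measure}\label{ss:caloric}
Let $\Omega\subset\R^{n+1}$ be open and $P\in\Omega$. Let $\xi_s=P+(B_{2s},-s)$, where $B$ is a standard Brownian motion in $\R^n$, and let $T$ be the exit time of $\xi$ from $\Omega$. The caloric measure $\omega$ of $\Omega$ with pole $P$ is the distribution of $\xi_T$ on the event $\{T<\infty\}$.

\begin{theorem}\label{t:caloric}
Let $A\subset\R^{n+1}$ be a Borel set.
\begin{enumerate}
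\item Let $\omega$ be a caloric measure of any open set, and suppose $\Hp(A)<\infty$. If $\omega|_A\ll\Hp$, then $\omega|_A$ is carried by a parabolically rectifiable set. If $\Hp|_A\ll\omega$, then $A$ is parabolically rectifiable.
\item Let $\omega^\pm$ be caloric measures of any two disjoint open sets, and suppose they are mutually absolutely continuous on $A$. Then there is a parabolically rectifiable set $A'\subset A$ with $\omega^\pm(A\setminus A')=0$ on which $\omega^+$, $\omega^-$, and $\Hp$ are mutually absolutely continuous.
\end{enumerate}
\end{theorem}

To our knowledge both statements were open. Bortz, Egert, Ferris, and Saari \cite{BEFS} obtained a covering by regular graphs from $\Hp|_{\partial\Omega}\ll\omega$ when $\partial\Omega$ is already a $\mathrm{Lip}(1,1/2)$ graph, and they asked about parabolic analogues of \cite{AHM}. Under Ahlfors regularity and scale-invariant hypotheses, uniform rectifiability is proved in \cite{BHMN1,BHMN2,BHHW}. For progress on the singular integral approach, see \cite{MMP,Hof}. The closest result to (2) is that of Mourgoglou and Puliatti \cite{MP}. Under regularity and capacity assumptions on the domains, they showed that $\omega^\pm|_A$ has flat tangent measures and parabolic dimension $n+1$.

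\begin{proof}
We use the upper density $\Theta^*$ and the set $\Sigma_0$ from Section~\ref{s:prelim}. Define
\begin{equation}\label{e:green}
g(Y)=G(P-Y)-\int G(Z-Y)\,d\omega(Z).
\end{equation}
For $\phi\in C_c^\infty(\R^{n+1})$, It\^o's formula for $G*\phi$ gives $\int g\phi=\mathbb E\int_0^T\phi(\xi_s)\,ds$. Hence $g\ge0$ a.e., and $g=0$ a.e.\ outside $\Omega$. Also $(\Delta+\partial_t)g=\omega$ away from $P$. After reversing time, $g$ therefore satisfies \eqref{e:setup} off the pole, and \eqref{e:green} is its standard representative. Time reversal preserves regular graphs. Part (2) now follows from Proposition~\ref{p:two} and Theorem~\ref{t:rect}, with $A'=A\cap\Sigma_0(g^+)\cap\Sigma_0(g^-)$.

For (1), let $R=\{0<\Theta^*(\omega,\cdot)<\infty\}\subset\partial\Omega$. Up to an $\omega$-null set, $R$ is a countable union of compact sets $E$ such that $\omega(Q_r(X))\le K_Er^{n+1}$ for all $X\in E$ and $r>0$. Since $G(X)\le C\|X\|^{-n}$, the potential $h=G*(\omega|_E)$ is bounded and continuous. It is caloric in $\Omega$ and vanishes at early times. By optional stopping,
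\[
\int_Eg\,d\omega=h(P)-\int h\,d\omega=0.
\]
So $\omega$-a.e.\ point of $R$ belongs to $\Sigma(g)$. By \eqref{e:density} the same is true of $\Hp$-a.e.\ point of $R$, and Theorem~\ref{t:rect} shows that $R$ is parabolically rectifiable. Finally, \eqref{e:density} gives $\omega(A\cap\{\Theta^*=0\})=0$ and $\Hp(\{\Theta^*=\infty\})=0$. Both claims in (1) follow.
\end{proof}

\section{Preliminaries}\label{s:prelim}

Section~\ref{ss:basic} lists the background facts we use. Section~\ref{ss:growth} relates the size of a subcaloric function to the mass of its Riesz measure.

\subsection{Notation and standard facts}\label{ss:basic}
The symbols $\na$, $D^2$, and $\dv$ act in the spatial variables, and $Q_r=Q_r(0)$. Constants depend only on $n$ unless the context indicates otherwise.

For a Radon measure $\mu$, let $\Theta^*(\mu,X)=\limsup_{r\to0}r^{-n-1}\mu(Q_r(X))$. For Borel sets $A$ and $\lambda>0$ we have \cite[2.10.19]{Fed}
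\begin{equation}\label{e:density}
\begin{aligned}
\Theta^*\ge\lambda\text{ on }A\quad&\Longrightarrow\quad\lambda\,\Hp(A)\le C\mu(A),\\
\Theta^*\le\lambda\text{ on }A\quad&\Longrightarrow\quad\mu(A)\le C\lambda\,\Hp(A).
\end{aligned}
\end{equation}
Besicovitch's covering theorem holds for the metric $\|X-Y\|$ \cite{Ito}, so Radon measures can be differentiated as usual. Thus, if $T$ is a signed Radon measure and $c$ is the density of its absolutely continuous part with respect to $\mu$, then
\begin{equation}\label{e:diff}
|T-c(X)\mu|(Q_r(X))=o\big(\mu(Q_r(X))\big)\quad\text{as }r\to0,\ \text{ for $\mu$-a.e. }X.
\end{equation}
Taking $T$ to be Lebesgue measure gives
\begin{equation}\label{e:lower}
\liminf_{r\to0}r^{-n-2}\mu(Q_r(X))>0\quad\text{for $\mu$-a.e. }X.
\end{equation}

Let $u$ satisfy \eqref{e:setup}. We use the representative for which $u+G*(\mu_u|_V)$ is caloric in $V$ for each open $V\Subset U$. It is upper semicontinuous and satisfies the mean value inequality on heat balls \cite{Wat}. Set
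\[
S_u(X,r)=\sup_{Q_r(X)}u,\qquad m_u(X,r)=r^{-n}\mu_u(Q_r(X)).
\]
We have $\na u\in L^2_{loc}$ and the standard inequalities
\begin{equation}\label{e:basic}
S_u(X,r)+m_u(X,r)\le\frac{C}{r^{n+2}}\int_{Q_{2r}(X)}u,\qquad\qquad H(u^2)\ge2|\na u|^2.
\end{equation}

We also need the eigenvalue inequality behind Caffarelli's formula; see \cite{CK} and \cite[Chapter 12]{CS}.

\begin{theorem}[Beckner-Kenig-Pipher]\label{t:BKP}
Let $\gamma$ be the standard Gaussian measure on $\R^n$. If $f,g\in W^{1,2}(\gamma)$ are nonnegative and nonzero, and $fg=0$ a.e., then
\[
\frac{\int|\na f|^2d\gamma}{\int f^2d\gamma}+\frac{\int|\na g|^2d\gamma}{\int g^2d\gamma}\ge2.
\]
\end{theorem}

This is usually stated for functions supported in disjoint open sets. To reduce to that case, approximate $f-g$ by smooth functions and take positive and negative parts.

\subsection{Growth estimates}\label{ss:growth}
Part (a) of the next lemma is a variant of Caffarelli's monotonicity formula, with the same proof. It is the only place where Theorem~\ref{t:BKP} is used. Part (b) concerns $u$ alone.

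\begin{lemma}\label{l:growth}
Let $u,v$ be bounded and satisfy \eqref{e:setup} in $Q_R(X)$, with $uv=0$ a.e. Let $0<r\le R$.
\begin{enumerate}
\item[(a)] $S_u(X,r)\,S_v(X,r)\le C(r/R)^2\,S_u(X,R)\,S_v(X,R)$.
\item[(b)] If $u(X)=0$, then
\[
S_u(X,r)\le C\Big(\frac rR\Big)^4S_u(X,R)+C\int_0^R\min\Big\{1,\frac{r^4}{s^4}\Big\}\,m_u(X,s)\,\frac{ds}s.
\]
\item[(c)] If $u(X)>0$, then $S_v(X,r)=O(r^4)$ as $r\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $X=0$, $R=1$, and $u,v\le1$.

{\it Step 1: A differential inequality.} Fix $\chi\in C_c^\infty(B_{1/4})$ with $0\le\chi\le1$ and $\chi=1$ on $B_{1/8}$. For $0\le t_0\le1/2$ and $0<\tau<1/4$, set
\begin{align*}
N_u(\tau)&=\int(\chi u)^2(y,t_0-\tau)\,G(y,\tau)\,dy+C_0\tau^5,\\
D_u(\tau)&=\int|\na(\chi u)|^2(y,t_0-\tau)\,G(y,\tau)\,dy.
\end{align*}
By \eqref{e:basic},
\[
H\big((\chi u)^2\big)\ge2|\na(\chi u)|^2+\dv(u^2\na\chi^2)-2u^2|\na\chi|^2.
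\]
The last two terms are supported in $|y|\ge1/8$. Their integral against $G(\cdot,\tau)$ is therefore at most $C_0\tau^4$ in absolute value, for a suitable $C_0(n)$. Hence, as distributions,
\begin{equation}\label{e:N}
N_u'\ge2D_u+2C_0\tau^4.
\end{equation}
We identify $N_u$ with its nondecreasing representative. For $r\le1/16$ and $t_0=5r^2$, the cylinder $Q_{2r}$ corresponds to $r^2<\tau<9r^2$, so \eqref{e:basic} gives
\begin{equation}\label{e:SN}
S_u(0,r)^2\le CN_u(\tau)\qquad\text{for }9r^2\le\tau\le10r^2.
\end{equation}

{\it Step 2: Proof of (a).} Let $\lambda_u(\tau)$ be the minimum of $2$ and $2\tau D_u/(N_u-C_0\tau^5)$, with $\lambda_u=2$ if the denominator vanishes. Theorem~\ref{t:BKP} and scaling give $\lambda_u+\lambda_v\ge2$ a.e., while \eqref{e:N} gives $N_u'\ge\lambda_uN_u/\tau$ a.e. So $\tau^{-2}N_uN_v$ is nondecreasing, and thus bounded by $C$. By \eqref{e:SN}, $S_u(0,r)S_v(0,r)\le Cr^2$.

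{\it Step 3: Proofs of (b) and (c).} Average \eqref{e:SN} in $\tau$, with $r=\theta$ a small dimensional constant. By homogeneity in $u$, we obtain
\begin{equation}\label{e:onestep}
S_u(0,\theta)\le\tfrac12\theta^4S_u(0,1)+C\|u\|_{L^2(A_\theta)},\qquad A_\theta=B_{1/4}\times(-5\theta^2,-4\theta^2).
\end{equation}
Suppose $u(0)=0$. The function $h=u+G*(\mu_u|_{Q_{1/2}})$ is nonnegative and caloric in $Q_{1/2}$. By Harnack's inequality, on $A_\theta$ we have
\[
u\le h\le Ch(0)\le C\int_{Q_{1/2}}\|Y\|^{-n}d\mu_u(Y)\le C\int_0^1m_u(0,s)\frac{ds}s.
\]
Rescaling, $S_u(0,\theta\rho)\le\theta^4S_u(0,\rho)+C\int_0^\rho m_u(0,s)\,ds/s$ for all $\rho\le1$. Iteration gives (b).

Suppose instead that $u(0)>0$. On any fixed heat ball centered at $0$, the function $u(\rho\circ\cdot)$ is at most $u(0)+o(1)$ as $\rho\to0$, and its weighted mean is at least $u(0)$. It therefore converges to $u(0)$ in measure on $A_\theta$. Since $uv=0$ a.e., this gives $\|v(\rho\circ\cdot)\|_{L^2(A_\theta)}\le o(1)S_v(0,\rho)$. Now \eqref{e:onestep} yields $S_v(0,\theta\rho)\le\theta^4S_v(0,\rho)$ for all small $\rho$, which implies (c).
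\end{proof}

By (b) and \eqref{e:basic}, on $\{u=0\}$ the quantities $\limsup_{r\to0}S_u(X,r)/r$ and $\Theta^*(\mu_u,X)$ are comparable. Define
\[
\Sigma_0(u)=\{X:u(X)=0,\ 0<\Theta^*(\mu_u,X)<\infty\}\subset\Sigma(u).
\]
By \eqref{e:density}, $\Hp(\Sigma(u)\setminus\Sigma_0(u))=0$, and $\mu_u$ and $\Hp$ have the same null sets in $\Sigma_0(u)$.

\section{The Regularization and the Square Function Estimate}

This section contains the main estimates of the paper. We say that $(u,E)$ is \emph{$K$-admissible} if $u$ satisfies \eqref{e:setup} in $Q_6$, the set $E$ is closed and contains $0$, and
\[
S_u(X,r)\le Kr\qquad\text{for all }X\in E\cap Q_2,\ 0<r\le4.
\]
We write $\mu=\mu_u$, and $d(X)$ for the parabolic distance from $X$ to $E$. Note that $\mu(Q_2)\le CK$.

\subsection{Smoothing away from $E$}
Fix $\eta\in C_c^\infty(Q_{1/10})$ with $\eta\ge0$ and $\eta=1$ near $0$. Let $G_\rho(X)=\eta(\rho^{-1}\circ X)G(X)$. Then $HG_\rho=\varphi_\rho-\delta_0$, where $\varphi_\rho(X)=\rho^{-n-2}\varphi(\rho^{-1}\circ X)$ for some $\varphi\in C_c^\infty(Q_{1/10})$, and $\|G_\rho\|_{L^1}=C\rho^2$. For $X\in Q_2$, define
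\begin{equation}\label{e:w}
w(X)=u(X)+\int_{E^c}G_{d(Y)}(X-Y)\,d\mu(Y),\qquad f(X)=\int_{E^c}\varphi_{d(Y)}(X-Y)\,d\mu(Y).
\end{equation}
We call $w$ the \emph{regularization} of $(u,E)$. The construction commutes with the rescalings $u\mapsto u^{X,r}$.

\begin{lemma}\label{l:reg}
Let $(u,E)$ be $K$-admissible. After modification on a null set, $w$ is nonnegative and $CK$-Lipschitz in $Q_1$ for the parabolic metric, and it vanishes on $E\cap Q_1$. In $Q_1\setminus E$ it is smooth, with $Hw=f$ and
\begin{equation}\label{e:pointwise}
|D^k\partial_t^lw|\le C_{k,l}\,K\,d^{1-k-2l}\qquad(k,l\ge0).
\end{equation}
Furthermore,
\begin{equation}\label{e:L1}
\int_{Q_1\setminus E}\big(|w-u|+|f|+d\,|\na f|\big)\le C\mu(Q_2\setminus E).
\end{equation}
\end{lemma}

\begin{proof}
The integrands in \eqref{e:w} vanish unless $\|X-Y\|<d(Y)/10$, and then $\frac9{10}d(Y)<d(X)<\frac{11}{10}d(Y)$. Hence $w=u=0$ on $E\cap Q_2$. Fubini's theorem gives \eqref{e:L1} and $Hw=\mu|_E+f$.

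Let $X\in Q_1\setminus E$, write $d=d(X)$, and let $\hat X\in E\cap Q_2$ be a nearest point. Put $M=S_u(\hat X,4d)\le4Kd$. By \eqref{e:basic}, $\mu(Q_d(X))\le CMd^n$. The values of $w$ and $f$ on $Q_{d/2}(X)$ involve only points $Y\in Q_d(X)$ with $d(Y)$ comparable to $d$. Therefore
\[
\int_{Q_{d/2}(X)}w\le CMd^{n+2},\qquad\sup_{Q_{d/2}(X)}|D^k\partial_t^lf|\le C_{k,l}Md^{-2-k-2l}.
\]
Interior estimates for $Hw=f$ give
\begin{equation}\label{e:pointwise2}
|D^k\partial_t^lw(X)|\le C_{k,l}\,S_u(\hat X,4d)\,d^{-k-2l},
\end{equation}
and \eqref{e:pointwise} follows. For the Lipschitz bound, use the derivative estimates when $\|X-Y\|\le d(X)/2$, and $0\le w\le CKd$ otherwise.
\end{proof}

\subsection{A family of divergence identities}
Let $F$ be a homogeneous polynomial on $\R^n$ of degree $q\ge2$. Below, $F$, its gradient $DF$, and its second derivatives $F_{ij}$ are evaluated at $\na w$. On $\{w>0\}$ define
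\begin{gather*}
V_F=F\,\na w-w\,D^2w\,DF-\frac2{q-1}\,ww_t\,DF,\qquad P_F=\frac{q+1}{q-1}\,wF,\\
A[w]=w\big(|D^2w|^2+w_t^2\big),
\end{gather*}
and extend all three by zero to $\{w=0\}$. By \eqref{e:pointwise}, on $\{w>0\}\cap Q_1$ we have
\begin{equation}\label{e:Vbound}
|V_F|+|P_F|\le C_FK^q|\na w|\le C_FK^{q+1}.
\end{equation}
So $T_F[w]:=\dv V_F+\partial_tP_F$ is a distribution in $Q_1$. We write $F_0(p)=|p|^2$.

\begin{proposition}\label{p:main}
Let $(u,E)$ be $K$-admissible.
\begin{enumerate}
\item[(i)] $A[w]\in L^1_{loc}(Q_1)$ and $\int_{Q_{1/2}}A[w]\le CK^3$.
\item[(ii)] Each $T_F[w]$ is a signed Radon measure in $Q_1$.
\item[(iii)] Suppose that $S_u(X,r)/r\to0$ as $r\to0$, uniformly for $X\in E\cap Q_2$. Then for $0\le\phi\in C_c^\infty(Q_1)$,
\[
\langle T_{F_0}[w],\phi\rangle\le CK^2\|\phi\|_\infty\,\mu(Q_2\setminus E).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
{\it Step 1: The pointwise identity.} On $\{w>0\}$ we have $\Delta w=w_t+f$ and $DF\cdot\na w=qF$. Summing over repeated indices,
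\begin{align*}
\dv(F\na w-wD^2w\,DF)&=Fw_t-w\,DF\cdot\na w_t-wF_{ij}w_{ik}w_{jk}+Ff-w\,DF\cdot\na f,\\
\dv(ww_t\,DF)&=qFw_t+w\,DF\cdot\na w_t+ww_tF_{ij}w_{ij},\\
\partial_t(wF)&=Fw_t+w\,DF\cdot\na w_t.
\end{align*}
With the coefficients $1$, $-\frac2{q-1}$, and $\frac{q+1}{q-1}$, the terms $Fw_t$ and $w\,DF\cdot\na w_t$ both cancel. Thus on $\{w>0\}$,
\begin{equation}\label{e:div}
\dv V_F+\partial_tP_F=R_F:=-wF_{ij}\Big(w_{ik}w_{jk}+\frac2{q-1}w_tw_{ij}\Big)+Ff-w\,DF\cdot\na f.
\end{equation}
For $F_0$ this reads
\[
R_{F_0}=-2w|D^2w|^2-4ww_t^2+(|\na w|^2-4ww_t)f-2w\na w\cdot\na f.
\]
Writing $\tilde f=|f|+d|\na f|$ and using \eqref{e:pointwise}, we get
\begin{equation}\label{e:R}
R_{F_0}\le-2A[w]+CK^2\tilde f,\qquad|R_F|\le C_F\big(K^{q-2}A[w]+K^q\tilde f\big).
\end{equation}

{\it Step 2: Cutting off along level sets.} Let $\zeta$ be smooth and nondecreasing, with $\zeta=0$ on $(-\infty,1]$ and $\zeta=1$ on $[2,\infty)$. For $s>0$ set
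\[
\zeta_s=\zeta(w/s),\qquad\pi_s=s^{-1}\zeta'(w/s)|\na w|^2,\qquad b_s=\int_0^w\zeta(\lambda/s)\,d\lambda.
\]
These functions vanish near $E$ and are smooth in $Q_1$. We have $0\le b_s\le w$ and $Hb_s=\zeta_sf+\pi_s$. Testing with a cutoff function and using \eqref{e:L1}, we find that for each compact $Z\subset Q_1$,
\begin{equation}\label{e:layer}
\int_Z\pi_s\le C_ZK\qquad\text{for all }s>0.
\end{equation}
Let $\Lambda=|\na w|^2+w|D^2w|+w|w_t|$ off $E$, and $\Lambda=0$ on $E$. Then $\Lambda\le CK^2$ and
\[
|V_F\cdot\na w+P_Fw_t|\le C_F|\na w|^q\Lambda.
\]
Multiply \eqref{e:div} by $\zeta_s\phi$, where $\phi\in C_c^\infty(Q_1)$, and integrate by parts. This gives
\begin{equation}\label{e:parts}
-\int\zeta_s(V_F\cdot\na\phi+P_F\phi_t)=\int\zeta_s\phi R_F+\mathcal E_s,\qquad|\mathcal E_s|\le C_FK^{q-2}\int|\phi|\Lambda\pi_s.
\end{equation}
As $s\to0$, the left side tends to $\langle T_F[w],\phi\rangle$.

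{\it Step 3: Conclusion.} Take $F=F_0$ and $\phi\ge0$ in \eqref{e:parts}. By \eqref{e:L1}, \eqref{e:Vbound}, \eqref{e:R}, and \eqref{e:layer}, we have $\int\zeta_s\phi A[w]\le C_\phi K^3$. Letting $s\to0$ proves (i).

It follows from (i) and \eqref{e:R} that every $R_F$, extended by zero, is locally integrable in $Q_1$. So \eqref{e:parts} gives $|\langle T_F[w],\phi\rangle|\le C_{F,Z}K^{q+1}\|\phi\|_\infty$ when $\phi$ is supported in a compact set $Z$. This is (ii).

Under the hypothesis of (iii), estimate \eqref{e:pointwise2} shows that $\Lambda\to0$ as $d\to0$. Hence $\Lambda$ is continuous in $Q_1$. It also vanishes on $\{w=0\}$, because a zero of $w$ outside $E$ is a minimum of a smooth function. Therefore $\Lambda\to0$ uniformly on $\{w\le2s\}\cap\operatorname{spt}\phi$ as $s\to0$, and \eqref{e:layer} gives $\mathcal E_s\to0$. Now (iii) follows from \eqref{e:parts}, \eqref{e:R}, and \eqref{e:L1}.
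\end{proof}

\subsection{Compactness}
The distributions $T_F$ pass to limits, despite being nonlinear in $w$.

\begin{lemma}\label{l:compact}
Let $(u_j,E_j)$ be $K$-admissible with regularizations $w_j$, and suppose $\mu_{u_j}(Q_2\setminus E_j)\to0$. Along a subsequence, $w_j\to W$ uniformly in $Q_1$ and in $C^\infty_{loc}(\{W>0\})$, and $u_j\to W$ in $L^1(Q_1)$. Moreover, $T_F[w_j]\to T_F[W]$ as distributions for every $F$, where $T_F[W]$ is defined by the same formula.
\end{lemma}

\begin{proof}
Uniform and $L^1$ convergence follow from Lemma~\ref{l:reg}. Since $w_j\le CKd_j$, each compact subset of $\{W>0\}$ eventually stays a fixed distance from $E_j$. So \eqref{e:pointwise} gives smooth convergence there. By \eqref{e:Vbound}, the fields $(V_F,P_F)$ of $w_j$ converge boundedly to those of $W$ on $\{W>0\}$.

To treat $\{W=0\}$, note that $\int_0^{s_0}\zeta'(\lambda/s)\,ds/s\ge1/2$ for $0<\lambda\le s_0$. Integrating \eqref{e:layer} in $s$ therefore gives
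\[
\int_{Z\cap\{0<w_j\le s_0\}}|\na w_j|^2\le C_ZKs_0.
\]
Take $s_0=\|w_j-W\|_\infty$. By \eqref{e:Vbound}, the fields tend to zero in $L^2(Z\cap\{W=0\})$.
\end{proof}

\section{Uniqueness of Blowups}\label{s:unique}

Let $u$ satisfy \eqref{e:setup}, and write $\mu=\mu_u$. Call a compact set $E\subset\Sigma_0(u)$ \emph{good} if there are $K,r_0>0$ such that $Q_{10r_0}(X)\subset U$ and $S_u(X,r)\le Kr$ for all $X\in E$ and $r\le4r_0$. Countably many good sets cover $\mu$-almost all of $\Sigma_0(u)$, and hence $\Hp$-almost all of $\Sigma(u)$.

For a good set $E$, formula \eqref{e:w} defines $w$ on $\{d<r_0\}$. If $X\in E$ and $r\le r_0$, then $w^{X,r}$ is the regularization of the $K$-admissible pair $(u^{X,r},\,r^{-1}\circ(E-X))$. In particular, $A[w]\,dX$ and $T_F[w]$ are Radon measures near $E$.

\begin{proposition}\label{p:unique}
Let $E$ be good. For $\mu$-a.e.\ $X\in E$, the functions $w^{X,r}$ converge locally uniformly as $r\to0$ to a nonzero function $a(y\cdot e)^++b(y\cdot e)^-$ with $a,b\ge0$. The functions $u^{X,r}$ have the same limit in $L^1_{loc}$.
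\end{proposition}

\begin{proof}
{\it Step 1: Choice of the point.} The measures $\mu|_{E^c}$ and $A[w]\,dX$ give no mass to $E$, and $\mu(Q_r(X))\le CKr^{n+1}$ on $E$. By \eqref{e:diff}, for $\mu$-a.e.\ $X\in E$ there are numbers $c_F$ such that
\begin{equation}\label{e:goodpoint}
\mu(Q_r(X)\setminus E)+\int_{Q_r(X)}A[w]+\big|T_F[w]-c_F\mu\big|(Q_r(X))=o(r^{n+1}).
\end{equation}
One null set serves for all $F$, because $T_F$ is linear in $F$ in each degree. Fix such a point $X$.

Apply Lemma~\ref{l:compact} at the scales $Rr_j$, for $R=1,2,\dots$. Every sequence $r_j\to0$ then has a subsequence along which $w^{X,r_j}\to W$ locally uniformly in $\R^{n+1}$ and $u^{X,r_j}\to W$ in $L^1_{loc}$. Call any such $W$ a blowup. It is nonnegative, $W(0)=0$, and by \eqref{e:goodpoint} and Lemma~\ref{l:compact},
\begin{equation}\label{e:limit}
D^2W=0\ \text{ and }\ W_t=0\ \text{ in }\{W>0\},\qquad\qquad T_F[W]=c_F\,HW\ \text{ in }\R^{n+1}.
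\end{equation}
Let $\theta(r)=r^{-1}\sup_{Q_r(X)}w$. Since $w\ge u$ a.e.\ and $X\in\Sigma(u)$, we have $\limsup_{r\to0}\theta(r)>0$. So some blowup is nonzero.

{\it Step 2: The gradients of a nonzero blowup are determined.} On each component of $\{W>0\}$, the function $W$ is affine in $y$, independent of time, and zero on the boundary. Each component is therefore a half-space, and
\[
W=\sum_{p\in\Pi}(p\cdot y-\alpha_p)^+,\qquad\alpha_p\ge0,
\]
where $\Pi$ consists of one nonzero vector, or of two that point in opposite directions. Let $\sigma_p$ be the restriction of $\Hp$ to $\{p\cdot y=\alpha_p\}$. On the component with gradient $p$ we have $V_F=F(p)p$, and $P_F$ is independent of time. So the second part of \eqref{e:limit} says
\begin{equation}\label{e:moments}
\sum_{p\in\Pi}F(p)|p|\,\sigma_p=c_F\sum_{p\in\Pi}|p|\,\sigma_p.
\end{equation}
In particular $\sum F(p)|p|=c_F\sum|p|$. Taking $F$ to be $|p|^2$ times an arbitrary monomial, we see that the numbers $c_F$ determine all moments of the finitely supported measure $\sum|p|^3\delta_p/\sum|p|$. Hence its support $\Pi$ is the same for all nonzero blowups.

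If $\Pi$ has two elements, then the two hyperplanes coincide. Otherwise \eqref{e:moments} would force $|p|^2p$ to have the same value at both elements. Since $\alpha_p\ge0$, both offsets are then zero.

Let $W_0=\sum_{p\in\Pi}(p\cdot y)^+$ and $a=\max_\Pi|p|$. We have shown that for every blowup $W$, including possibly zero, there is $\alpha\in[0,\infty]$ with
\begin{equation}\label{e:profile}
R^{-1}\sup_{Q_R}W=(a-\alpha/R)^+\qquad\text{for all }R>0,
\end{equation}
and that $\alpha=0$ only if $W=W_0$.

{\it Step 3: The offset vanishes.} If \eqref{e:profile} is at most $a/2$ at $R=1$, then it is zero at $R=1/2$. By compactness, for each $\e>0$ there is $r_\e>0$ such that
\[
r<r_\e\ \text{ and }\ \theta(r)\le a/2\quad\Longrightarrow\quad\theta(r/2)\le\e.
\]
Suppose $\theta(r)\le a/2$ for some $r<r_{a/2}$. By induction $\theta(2^{-k}r)\le a/2$ for all $k$, and the same implication then gives $\theta(2^{-k}r)\to0$. Since $\theta(\rho)\le2\theta(\rho')$ for $\rho\le\rho'\le2\rho$, this contradicts $\limsup\theta>0$. Therefore $\theta(r)>a/2$ for all small $r$. So for every blowup, \eqref{e:profile} is at least $a/2$ for all $R>0$. This forces $\alpha=0$ and $W=W_0$.
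\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:unique}]
On $\{u=0\}\setminus\Sigma(u)$ the rescalings tend to zero locally uniformly. At $\Hp$-a.e.\ point of $\Sigma(u)$ they are locally bounded and converge in $L^1_{loc}$ by Proposition~\ref{p:unique}, hence also in $L^2_{loc}$. In either case call the limit $W$. For the gradients we argue as in \cite[Section 3.4]{AKN}. If $0\le\phi\in C_c^\infty$, then \eqref{e:basic} gives
\[
\limsup_{r\to0}\,2\int|\na u^{X,r}|^2\phi\le\int W^2(\Delta\phi+\phi_t)=2\int|\na W|^2\phi.
\]
Thus the gradients converge weakly with no loss of norm, and so they converge strongly.
\end{proof}

\section{Rectifiability}

Uniqueness of blowups quickly yields Lipschitz graphs. The remaining work is to control half a time derivative, which we extract from Proposition~\ref{p:main}(i). Transferring a square function bound to a parametrization of the level sets is an idea from \cite{BHMN1}. The last step below is the easy half of a criterion of Strichartz type \cite{Str}.

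\begin{proof}[Proof of Theorem~\ref{t:rect}]
{\it Step 1: A Lipschitz graph.} It suffices to treat a good set $E$, with constants $K,r_0$ and regularization $w$. Given a nonzero function $W_*$ of the form \eqref{e:blowup}, $\e>0$, and $\rho\le r_0/100$, consider the compact set of points $X\in E$ where
\begin{equation}\label{e:close}
\|w^{X,r}-W_*\|_{L^\infty(Q_3)}\le\e\qquad\text{for all }0<r\le10\rho.
\end{equation}
For any choice of $\e=\e(W_*)>0$, countably many of these sets cover almost all of $E$, by Proposition~\ref{p:unique} and the Lindel\"of property. After a rotation and multiplication of $u$ by a constant, we may assume $W_*=x_n^++bx_n^-$. It is then enough to prove the following. If $\e$ is small depending on $n$ and $K$, then any compact $E'\subset E$ of diameter at most $\rho$ on which \eqref{e:close} holds lies in a regular graph with Lipschitz constant at most $2\e$. From now on constants may depend on $K$.

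For distinct $X,Y\in E'$, use \eqref{e:close} at both points with $r=\|X-Y\|$. Since $w=0$ on $E$, we get $|x_n-y_n|\le\e\|X-Y\|$. Write points as $(z,x_n)$ with $z=(x',t)$. Then $E'$ is the graph of a $2\e$-Lipschitz function $\psi$ over a compact set $Z$. Extend it by
\[
\psi(z)=\min\Big\{\max_Z\psi,\ \min_{\hat z\in Z}\big(\psi(\hat z)+2\e\|z-\hat z\|\big)\Big\}.
\]
Let $\delta(z)$ be the parabolic distance from $z$ to $Z$, and let $z_s=(x',t+s)$. The extension is $2\e$-Lipschitz. Since $\big|\|z_s-\hat z\|^2-\|z-\hat z\|^2\big|\le|s|$, it also satisfies
\begin{equation}\label{e:easy}
|\psi(z_s)-\psi(z)|\le\min\{\rho,\ |s|/\delta(z)\}.
\end{equation}

{\it Step 2: Level sets.} Suppose $0<r\le10\rho$ and $\delta(z)\le2r$. Let $\hat z\in Z$ be nearest to $z$, and let $X=(\hat z,\psi(\hat z))$. Under the rescaling at $X$ by $r$, the point $(z,\psi(z)+r)$ becomes a point $Y\in\overline{Q_2}$ with $|y_n-1|\le4\e$. On $Q_{1/2}(Y)$ we have $|w^{X,r}-x_n|\le\e$. So $w^{X,r}\ge1/4$ there, and \eqref{e:pointwise} gives $|D^2w^{X,r}|\le C$ there. By interpolation, for small $\e$,
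\[
|w(z,\psi(z)+r)-r|\le5\e r,\qquad\tfrac12\le\partial_nw(z,\psi(z)+r)\le2.
\]
Hence, whenever $0<\lambda\le4\rho$ and $\delta(z)\le\lambda$, there is exactly one number $\Psi(z,\lambda)$ with
\[
w(z,\Psi(z,\lambda))=\lambda,\qquad\lambda/2<\Psi(z,\lambda)-\psi(z)<2\lambda.
\]
By the implicit function theorem $\Psi$ is smooth, with $\frac12\le\Psi_\lambda\le2$, $|\Psi_t|\le2|w_t|$, and $|\Psi_{\lambda\lambda}|\le8|D^2w|$.

Let $\Delta_r$ be any parabolic ball of radius $r$ in the $z$ variables, and put $\ell=\min\{r,\rho\}$. The points $(z,\Psi(z,\lambda))$ with $z\in\Delta_{2r}$ and $\delta(z)\le\lambda\le4\ell$ lie in a single cylinder $Q_{10\ell}(X)$ with $X\in E'$. Changing variables and applying Proposition~\ref{p:main}(i) at scale $20\ell$, we obtain
\begin{equation}\label{e:Psi}
\iint_{\{z\in\Delta_{2r},\ \delta(z)\le\lambda\le4\ell\}}\lambda\,(\Psi_t^2+\Psi_{\lambda\lambda}^2)\,d\lambda\,dz\le Cr^{n+1}.
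\end{equation}

{\it Step 3: A Carleson estimate.} We claim that
\begin{equation}\label{e:Carleson}
\int_{\Delta_r}\int_0^r\frac{|\psi(z_{\lambda^2})-\psi(z)|^2}{\lambda^3}\,d\lambda\,dz\le Cr^{n+1}.
\end{equation}
The ranges $\lambda<\delta(z)$ and $\lambda>\rho$ are controlled by \eqref{e:easy}. For $\lambda\le\ell$ and $\delta(z)\le2\lambda$, set
\[
\Phi(z,\lambda)=2\Psi(z,2\lambda)-\Psi(z,4\lambda)=4\lambda\int_{2\lambda}^{4\lambda}\Xi(z,s)\frac{ds}{s^2},\qquad\Xi(z,s)=\Psi(z,s)-s\Psi_\lambda(z,s).
\]
Thus $\Phi$ is an average of $\Xi$. We have $|\Xi(z,s)-\psi(z)|\le4s$ and $\partial_s\Xi=-s\Psi_{\lambda\lambda}$. Integrating from $s=\delta(z)$ gives
\[
|\Phi(z,\lambda)-\psi(z)|\le\beta(z,\lambda):=4\delta(z)+\int_{\delta(z)}^{4\lambda}s\,|\Psi_{\lambda\lambda}(z,s)|\,ds.
\]
If $\delta(z)\le\lambda\le\ell$, then $\delta(z_s)\le2\lambda$ for $0\le s\le\lambda^2$. Consequently
\[
|\psi(z_{\lambda^2})-\psi(z)|^2\le3\beta(z,\lambda)^2+3\beta(z_{\lambda^2},\lambda)^2+3\lambda^2\int_0^{\lambda^2}\Phi_t(z_s,\lambda)^2\,ds.
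\]
After translating in $t$ for each fixed $\lambda$, we see that the remaining part of \eqref{e:Carleson} is at most
\[
C\iint_{\{z\in\Delta_{2r},\ \delta(z)/2\le\lambda\le\ell\}}\big(\lambda^{-3}\beta^2+\lambda\Phi_t^2\big)\,d\lambda\,dz.
\]
The term with $\Phi_t$ is bounded by \eqref{e:Psi}. For the term with $\beta$, use $\int_{\delta/2}^\infty\delta^2\lambda^{-3}d\lambda\le2$ together with Hardy's inequality
\[
\int_0^\infty\Big(\int_0^\lambda g\Big)^2\frac{d\lambda}{\lambda^3}\le\int_0^\infty g^2\,\frac{d\lambda}\lambda,\qquad g(s)=s\,|\Psi_{\lambda\lambda}(z,s)|\,1_{(\delta(z),4\ell)}(s),
\]
and then \eqref{e:Psi} again. This proves \eqref{e:Carleson}.

{\it Step 4: The half derivative.} We bound the mean oscillation of $D_t^{1/2}\psi$ on an arbitrary parabolic ball. The Lipschitz bound and \eqref{e:Carleson} are scale invariant, so we may take the ball to be $\Delta_1(0)$ and assume $\psi(0)=0$. Let $\vartheta\in C_c^\infty(-3,3)$ equal $1$ on $[-2,2]$, and split $\psi=\psi_1+\psi_2$ with $\psi_1=\vartheta(t)\psi$. By Plancherel's theorem and \eqref{e:Carleson},
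\[
\int_{|x'|<1}\int_\R|D_t^{1/2}\psi_1|^2\,dt\,dx'=c\int_{|x'|<1}\iint_{\R^2}\frac{|\psi_1(x',t)-\psi_1(x',s)|^2}{|t-s|^2}\,dt\,ds\,dx'\le C.
\]
On $\Delta_1(0)$ we have $D_t^{1/2}\psi_2(x',t)=-c'\int\psi_2(x',s)|t-s|^{-3/2}ds$. By the Lipschitz bound, this differs from its value at the origin by at most
\[
C\int_{|s|>2}\big(|s|^{-3/2}+|s|^{1/2}|s|^{-5/2}\big)ds\le C.
\]
So the graph of $\psi$ is regular.
\end{proof}

\begin{corollary}\label{c:density}
On $\Sigma_0(u)$ we have $\mu_u=(a+b)\Hp$, with $a,b$ as in \eqref{e:blowup}.
\end{corollary}

\begin{proof}
Let $c_n=\Hp(Q_1\cap\{x_n=0\})$. At a point where \eqref{e:blowup} holds, $Hu^{X,r}$ converges weakly to $(a+b)\Hp|_{\{y\cdot e=0\}}$. Hence $\mu_u(Q_r(X))/(c_nr^{n+1})\to a+b$. If $X$ lies on a graph $\Gamma$ with Lipschitz constant $L$, then $\Hp(\Gamma\cap Q_r(X))/(c_nr^{n+1})$ lies between $(1+L)^{-n-1}$ and $(1+L)^{n+1}$. By \eqref{e:diff}, the density of $\mu_u$ on $\Gamma\cap\Sigma_0(u)$ equals $a+b$ up to these factors. Theorem~\ref{t:rect} allows us to take $L$ arbitrarily small.
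\end{proof}

\section{The ACF Limit and Quantitative Estimates}

In this section $u,v$ satisfy \eqref{e:setup} and $uv=0$ a.e. We first show that the common part of $\mu_u$ and $\mu_v$ has positive and finite upper density. We then prove Theorems~\ref{t:two} and~\ref{t:ell}.

\subsection{Nondegeneracy}
In the following proof, the observation that $u-v$ blows up to a solution of the equation comes from the two-phase literature; see \cite{KPT,MP}.

\begin{proposition}\label{p:two}
The measure $\sqrt{\mu_u\mu_v}$ is carried by $\Sigma_0(u)\cap\Sigma_0(v)$.
\end{proposition}

\begin{proof}
{\it Step 1: Reduction to zero density.} Let $D$ be the set where $0<d\mu_u/d(\mu_u+\mu_v)<1$. It carries $\sqrt{\mu_u\mu_v}$, and on $D$ this measure has the same null sets as $\mu_u$ and $\mu_v$. By Lemma~\ref{l:growth}(c), \eqref{e:basic}, and \eqref{e:lower}, we have $\mu_v(\{u>0\})=\mu_u(\{v>0\})=0$. Together with \eqref{e:diff}, this shows that for $\mu_u$-a.e.\ $X\in D$ there is $c(X)\in(0,\infty)$ with
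\begin{equation}\label{e:lebesgue}
u(X)=v(X)=0,\qquad|\mu_u-c(X)\mu_v|(Q_r(X))=o\big(\mu_u(Q_r(X))\big).
\end{equation}
At such a point $m_u(X,r)$ and $m_v(X,r)$ are comparable for small $r$. Their product is $O(r^2)$ by Lemma~\ref{l:growth}(a), so both upper densities are finite. It remains to show that $\Theta^*(\mu_u,X)>0$ for $\mu_u$-a.e.\ $X\in D$.

Suppose not. By Lemma~\ref{l:growth}(b) and Egorov's theorem, there are a compact set $E\subset D$ with $\mu_u(E)>0$ and constants $L,r_0$ with the following properties. On $E$, \eqref{e:lebesgue} holds, $L^{-1}\le m_u(X,r)/m_v(X,r)\le L$ for $r\le r_0$, and $S_u(X,r)/r\to0$ uniformly as $r\to0$. Translate so that $0\in E$ is a $\mu_u$-density point of $E$ at which \eqref{e:lower} holds, and multiply $v$ by a constant so that $c(0)=1$. Below, constants may depend on all these data, but not on the index $j$.

{\it Step 2: Choice of scales.} Write $m(s)=m_u(0,s)$, so that $cs^2\le m(s)\le Cs$ for $s\le r_0$. Let $\kappa(s)=\max\{s^{1/2},s^3\}$. The supremum of $m(s)/\kappa(js)$ over $0<s\le r_0$ is finite, and it is at least $cj^{-2}$ for large $j$. Choose $r_j$ at which this quotient is at least half its supremum. For $s$ bounded away from zero the quotient is $O(j^{-3})$, so $r_j\to0$. Since $\kappa$ is submultiplicative,
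\[
m(s)\le2\,m(r_j)\,\kappa(s/r_j)\qquad\text{for }0<s\le r_0.
\]
Lemma~\ref{l:growth}(b) now gives
\[
S_u(0,40r_j)+S_v(0,40r_j)\le C\big(r_j^4+m(r_j)\big)\le Cm(r_j).
\]
Define
\[
u_j(Y)=\frac{u(2r_j\circ Y)}{m(r_j)},\qquad v_j(Y)=\frac{v(2r_j\circ Y)}{m(r_j)},\qquad E_j=(2r_j)^{-1}\circ E.
\]
These functions are uniformly bounded in $Q_{20}$, so $\mu_{u_j}(Q_2)\le C$. By our choice of the origin,
\begin{equation}\label{e:small}
\mu_{u_j}(Q_{1/2})=2^{-n},\qquad\mu_{u_j}(Q_2\setminus E_j)\to0,\qquad|\mu_{u_j}-\mu_{v_j}|(Q_2)\to0.
\end{equation}
For $X\in E_j\cap Q_2$ and $s\le4$, Lemma~\ref{l:growth}(a) with $R=8$ gives
\[
m_{u_j}(X,s)^2\le Cm_{u_j}(X,s)\,m_{v_j}(X,s)\le CS_{u_j}(X,2s)\,S_{v_j}(X,2s)\le Cs^2.
\]
By Lemma~\ref{l:growth}(b), the pairs $(u_j,E_j)$ are $K$-admissible with $K$ independent of $j$.

{\it Step 3: A contradiction of signs.} Let $W$ be a limit given by Lemma~\ref{l:compact}. Each pair $(u_j,E_j)$ satisfies the hypothesis of Proposition~\ref{p:main}(iii). So \eqref{e:small} gives
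\begin{equation}\label{e:sign}
T_{F_0}[W]\le0\quad\text{in }Q_1,\qquad\text{and}\qquad HW\neq0.
\end{equation}
The functions $u_j-v_j+G*\big((\mu_{u_j}-\mu_{v_j})|_{Q_2}\big)$ are caloric in $Q_2$ and bounded in $L^1(Q_2)$, and the potentials tend to zero in $L^1(Q_2)$. Along a subsequence, therefore, $u_j-v_j$ converges in $L^1(Q_1)$ to a caloric function $h$. Since $u_j=(u_j-v_j)^+$ a.e., we have $W=h^+$.

If $\na h$ vanished at every zero of $h$, then $\na W$ would be locally Lipschitz, and we would have $HW=1_{\{h>0\}}Hh=0$. So $h$ has a zero in $Q_1$ where $\na h\ne0$. Near this point $\{h=0\}$ is a smooth hypersurface. The field $(V_{F_0},P_{F_0})$ of $W$ is smooth up to this hypersurface from the side $\{h>0\}$, with boundary value $(|\na h|^2\na h,0)$. By the divergence theorem, $T_{F_0}[W]$ is locally the sum of a bounded function and the positive singular measure
\[
\frac{|\na h|^4}{(|\na h|^2+h_t^2)^{1/2}}\ \cH^n|_{\{h=0\}},
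\]
where $\cH^n$ is Euclidean surface measure. This contradicts \eqref{e:sign}.
\end{proof}

\subsection{The value of the limit}

\begin{proof}[Proof of Theorem~\ref{t:two}]
Translate the point under consideration to the origin, and normalize as in the proof of Lemma~\ref{l:growth}, now with $t_0=0$. By \eqref{e:N},
\begin{equation}\label{e:IN}
2r^2I_0(r;u)\le N_u(\tau)\qquad\text{for }\tau>r^2.
\end{equation}
In particular $I_0(r;u)=O(r^{-2})$. Changing $\chi$ alters $I_0$ by a term that is exponentially small as $r\to0$, so it does not affect $J_0(0^+)$.

If $u(0)>0$, then Lemma~\ref{l:growth}(c) gives $N_v(\tau)=O(\tau^4)$, and hence $J_0(r)=O(r^4)$. The same holds if $v(0)>0$. Thus $\Gamma^*\subset\{u=v=0\}$.

At $\Hp$-a.e.\ point of $\{u=0\}$, we have $S_u(0,r)=O(r)$ and \eqref{e:blowup} holds. Average \eqref{e:IN} over $r^2<\tau<(1+\e)r^2$. Using dominated convergence and $\int(y_1^+)^2G(y,\tau)\,dy=\tau$, we get
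\[
\limsup_{r\to0}2I_0(r;u)\le(1+\e/2)(a^2+b^2).
\]
Convergence of the gradients gives $\liminf_{r\to0}2I_0(r;u)\ge a^2+b^2$. Hence $I_0(r;u)\to(a^2+b^2)/2$, and likewise for $v$.

It follows that, outside a null set, $J_X(0^+)>0$ exactly when $X\in\Sigma(u)\cap\Sigma(v)$. At such a point the two blowups are nonzero and their product vanishes. So they have the form $a(y\cdot e)^+$ and $b(y\cdot e)^-$, and $J_X(r)\to a^2b^2/4$. By Corollary~\ref{c:density}, $\sqrt{\mu_u\mu_v}=\sqrt{ab}\,\Hp$ on $\Sigma_0(u)\cap\Sigma_0(v)$. Proposition~\ref{p:two} completes the proof of \eqref{e:identity}.
\end{proof}

\subsection{Time-independent functions}

\begin{proof}[Proof of Theorem~\ref{t:ell}]
{\it Step 1: The qualitative statements.} Regard $u,v$ as functions on $B_{10}\times\R$. Then $\mu_u=\Delta u\otimes dt$, and $\Sigma_0(u)=\Sigma'(u)\times\R$ for a set $\Sigma'(u)\subset B_{10}$. A set of parabolic diameter $r$ projects into a time interval of length $r^2$. Hence almost every time slice of an $\Hp$-null set is $\cH^{n-1}$-null. Time slices of regular graphs are Lipschitz graphs. Theorems~\ref{t:rect} and~\ref{t:unique} therefore show that $\Sigma'(u)$ is rectifiable, and that \eqref{e:blowup} holds in $W^{1,2}_{loc}(\R^n)$ at $\cH^{n-1}$-a.e.\ zero of $u$. As in Corollary~\ref{c:density}, $\Delta u=(a+b)\cH^{n-1}$ on $\Sigma'(u)$.

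The Riesz decomposition of $u^2$ in $B_{2r}(x)$ and the inequality $\Delta(u^2)\ge2|\na u|^2$ give
\begin{equation}\label{e:energy}
\int_{B_r(x)}\frac{|\na u|^2}{|x-y|^{n-2}}\,dy\le CS_u(x,2r)^2.
\end{equation}
By Lemma~\ref{l:growth}(c), it follows that $J^{\rm ell}_x(0^+)=0$ unless $u(x)=v(x)=0$. At a point where \eqref{e:blowup} holds, \eqref{e:energy} controls the contribution near the singularity of the weight. So $r^{-2}$ times the left side of \eqref{e:energy} tends to $|\mathbb S^{n-1}|(a^2+b^2)/4$. The remaining qualitative assertions now follow from Proposition~\ref{p:two}, as in the last paragraph of the previous proof.

{\it Step 2: The covering estimate.} We claim that
\begin{equation}\label{e:product}
S_u(0,1)\,S_v(0,1)\le C\,\Delta u(B_4)\,\Delta v(B_4).
\end{equation}
In $B_4$ write $u=h-g$, where $h$ is harmonic and $g$ is the Green potential of $\Delta u$. Then $\int g\le C\Delta u(B_4)$. By Harnack's inequality, $g=h\ge cS_u(0,2)$ on $Z=\{u=0\}\cap B_2$. Thus $|Z|\,S_u(0,2)\le C\Delta u(B_4)$. On the other hand, $S_v(0,1)\le C\int_{B_2}v\le C|Z|\,S_v(0,2)$. Combining these,
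\[
S_v(0,1)\,S_u(0,2)\le C\,\Delta u(B_4)\,S_v(0,2).
\]
Multiplying by the same inequality with $u$ and $v$ exchanged proves \eqref{e:product}.

By \eqref{e:energy} and a rescaling of \eqref{e:product},
\[
r^{n-1}J_x^{\rm ell}(r)^{1/4}\le C\big(\Delta u(B_{8r}(x))\,\Delta v(B_{8r}(x))\big)^{1/2}.
\]
Sum this over a maximal $r$-separated subset $\{x_1,\dots,x_N\}$ of $\{x\in B_1:J^{\rm ell}_x(r)\ge\e\}$. The balls $B_{8r}(x_i)\subset B_2$ have bounded overlap, so the Cauchy-Schwarz inequality gives
\[
N\,r^{n-1}\e^{1/4}\le C\big(\Delta u(B_2)\,\Delta v(B_2)\big)^{1/2}\le CJ_0^{\rm ell}(4)^{1/4}.
\]
In the last step we used $\Delta u(B_2)\le C\|\na u\|_{L^2(B_4)}$ and the same bound for $v$. This is \eqref{e:cover}.
\end{proof}

\end{document}
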